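\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\un}{\underline}
\newcommand{\ov}{\overline}
\newcommand{\ot}{\otimes}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lap}{\mathit{Lap}}
\newcommand{\Pos}{\mathit{Pos}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{A Laplacian proof of Soergel's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

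\begin{abstract}
We give a short proof of Soergel's conjecture, a theorem of Elias and
Williamson, for an arbitrary Coxeter system. It rests on the identity
$dd^*+d^*d=L$ on a Rouquier complex, and uses neither the hard
Lefschetz theorem nor the Hodge-Riemann bilinear relations. We then
deduce both of these from the same identity, without a limiting
argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kazhdan and Lusztig conjectured in 1979 that the polynomials which now
bear their names have non-negative coefficients, for every Coxeter
system \cite{KL1}. For finite and affine Weyl groups they proved this
by means of intersection cohomology \cite{KL2}. Soergel
\cite{S1,S2,S3} later attached to any Coxeter system a category of
bimodules over a polynomial ring, whose split Grothendieck group is
the Hecke algebra. He conjectured that its indecomposable objects give
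the Kazhdan-Lusztig basis, a statement which makes positivity evident.
For Weyl groups he derived it from the decomposition theorem
\cite{BBD}.

The general case was settled by Elias and Williamson \cite{EW1},
following the Hodge-theoretic approach of de Cataldo and Migliorini to
the decomposition theorem \cite{dCM1,dCM2}. The problem is to show
that certain \emph{local intersection forms} are non-degenerate. Elias
and Williamson embed them in primitive subspaces of Soergel modules,
where the Hodge-Riemann relations make them definite. They obtain
these relations by a limiting argument from hard Lefschetz for a
family of operators. Hard Lefschetz in turn comes from the
Hodge-Riemann relations for shorter elements and a study of minimal
Rouquier complexes. The accounts in \cite{Ri,EMTW} follow this plan,
and it has been adapted to local, relative and singular settings
\cite{W2,EW2,Pa}. Amini, Huh and Larson \cite{AHL} have proved an
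abstract decomposition theorem, which takes hard Lefschetz and the
Hodge-Riemann relations as its hypotheses.

In this paper we show that the local intersection forms can be treated
directly. Up to a sign, such a form equals a sum of forms of the same
kind attached to shorter elements, and these all have the same sign.
The resulting induction involves no Lefschetz theory.

\subsection{Results}\label{sec:results}

Let $(W,S)$ be a Coxeter system, with Hecke algebra $\HC$, standard
basis $\{H_x\}$ and Kazhdan-Lusztig basis $\{\un H_x\}$. We work with
the same real representation $\hg$ of $W$ as \cite{EW1}, and write $R$
for its ring of polynomial functions. Let $B_x$ be the indecomposable
Soergel bimodule indexed by $x\in W$, and $\ch(B_x)\in\HC$ its
character. The definitions are recalled in \S\ref{sec:background}. All
statements in this subsection are due to Elias and Williamson; it is
the proofs that are new.

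\begin{thm}[Soergel's conjecture]\label{thm:SC}
The equality $\ch(B_x)=\un H_x$ holds for every $x\in W$.
\end{thm}

Characters have non-negative coefficients, and a tensor product
$B_x\ot_RB_y$ is a sum of shifts of the $B_z$. This gives:

\begin{cor}
The coefficients of $\un H_x$ in the standard basis, and those of
$\un H_x\un H_y$ in the Kazhdan-Lusztig basis, lie in
$\ZM_{\ge0}[v^{\pm1}]$.
\end{cor}

Fix $\rho\in\hg^*$ which is positive on all simple coroots. It acts by
left multiplication on $\ov{B_x}:=B_x\ot_R\RM$. We shall see that
$B_x$ has an \emph{intersection form} $\langle-,-\rangle$
(\S\ref{sec:forms}), unique up to a positive scalar. It induces a real
form on $\ov{B_x}$.

\begin{thm}[Hard Lefschetz]\label{thm:HL}
For $k\ge0$ the map $\rho^k:(\ov{B_x})^{-k}\to(\ov{B_x})^{k}$ is
bijective.
\end{thm}

\begin{thm}[Hodge-Riemann bilinear relations]\label{thm:HR}
For $k\ge0$ with $k\equiv\ell(x)\bmod 2$, the form
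$\langle a,\rho^kb\rangle$ is $(-1)^{(\ell(x)-k)/2}$-definite on the
kernel of $\rho^{k+1}$ in $(\ov{B_x})^{-k}$.
\end{thm}

\subsection{Outline of the proof}

Let $w=xs>x$, and assume Theorem \ref{thm:SC} for elements shorter
than $w$. We must split the superfluous summands $B_y$ off $B_xB_s$. A
degree zero map $f:B_y\to B_xB_s$ splits one off as soon as the real
number $f^*f$ is non-zero, where $f^*$ denotes the adjoint of $f$.

Now $B_xB_s$ is the first term of a Rouquier complex
\[
G_0=B_xB_s\xrightarrow{\ D\ }G_1\xrightarrow{\ D\ }G_2\longrightarrow\cdots.
\]
Its terms carry forms and, suitably scaled, its differential satisfies
\begin{equation}\label{eq:introlap}
DD^*+D^*D=L_w,\qquad\text{where }L_w(b):=\rho\cdot b-b\cdot w^{-1}(\rho).
\end{equation}
Let $\nu:B_y\to G_1$ be a non-zero map of degree $-1$. Then $\nu^*\nu$
is an endomorphism of $B_y$ of degree $-2$, so it is zero. Since $L_w$
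commutes with $\nu$, \eqref{eq:introlap} yields
\begin{equation}\label{eq:introkey}
(D^*\nu)^*(D^*\nu)=-(D\nu)^*(D\nu).
\end{equation}
The left side is $f^*f$ for the map $f=D^*\nu:B_y\to B_xB_s$. The
right side is computed in $G_2$, which only involves shorter elements.
By induction it is a sum of terms of one sign, and one of these terms
is visibly non-zero.

We use \eqref{eq:introkey} in every cohomological degree. Each $\nu$
generates an orthogonal direct summand of $G$ with four pieces, the
images of $\nu$, $D\nu$, $D^*\nu$ and $D^*D\nu$. After all such
summands have been removed, \eqref{eq:introlap} still holds and no
shifted $B_y$ remains. Taking the Euler characteristic shows that the
first term of what is left has character $\un H_w$. What is left is
also the complex needed for the next step of the induction.

\subsection{Note to the reader}

The proof of Theorem \ref{thm:SC} ends with \S\ref{sec:SC}. Besides
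standard facts on Coxeter groups and Hecke algebras, its only inputs
are Soergel's classification and hom formula (Theorem
\ref{thm:soergel}), on which \cite{EW1} also rests. No result of
\cite{EW1} is assumed. We have no need of the embedding theorem, the
deformed Lefschetz operators, the homotopy category and its perverse
filtration, the splitting theorem of \cite{LW}, or singular Soergel
bimodules \cite{W1}.

Several of the ideas have earlier sources. The complexes are
Rouquier's \cite{Ro}. From \cite{EW1} we take the induced forms, the
signs of the local intersection forms, and the plan of carrying linear
Rouquier complexes with signed forms through the induction; see
\cite[\S\S3.6, 6.5, 6.6]{EW1}. The isotropy in Lemma \ref{lem:descent}
has a counterpart in \cite[\S6.6]{EW1}, and our language of
polarizations follows \cite{EW2}. In cohomological degree zero,
\eqref{eq:introlap} is the factorization of the Lefschetz operator in
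\cite[\S6.7]{EW1}. That $L_w$ is null-homotopic on a Rouquier complex
is well known in link homology \cite{GH,GKS}. What we add is to take
the adjoint of the differential as the homotopy, to preserve this
property by cancelling orthogonally, and to read off definiteness from
\eqref{eq:introkey}.

\section{The Hecke algebra and Soergel bimodules}\label{sec:background}

\subsection{Coxeter systems and the Hecke algebra}

Write $\ell$ for the length function, $\le$ for the Bruhat order and
$m_{st}$ for the order of $st$. Let $\hg$ be a finite dimensional real
vector space with linearly independent families
$\{\alpha_s\}_{s\in S}\subset\hg^*$ and
$\{\alpha_s^\vee\}_{s\in S}\subset\hg$ satisfying
$\alpha_s(\alpha_t^\vee)=-2\cos(\pi/m_{st})$, of the least possible
dimension. It is a reflection faithful representation of $W$
\cite[Proposition 2.1]{S3}, with
$s(\lambda)=\lambda-\lambda(\alpha_s^\vee)\alpha_s$ for
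$\lambda\in\hg^*$. Recall that $\rho(\alpha_s^\vee)>0$ for all $s$. If
$xs>x$ then $x(\alpha_s^\vee)$ is a non-negative combination of simple
coroots \cite[\S5.4]{Hu}. Thus
\begin{equation}\label{eq:pos}
(x^{-1}\rho)(\alpha_s^\vee)>0\qquad\text{if }xs>x.
\end{equation}

We normalize the $\ZM[v^{\pm1}]$-algebra $\HC$ as in \cite{S4}. So
$H_xH_s=H_{xs}$ if $xs>x$, and $\un H_s=H_s+v$. The bar involution is
a ring automorphism, and $\un H_x$ is the unique bar-invariant element
of $H_x+\sum_{y\in W}v\ZM[v]H_y$. If $zs<z$ then
$\un H_z\un H_s=(v+v^{-1})\un H_z$. See \cite{KL1} and
\cite[\S2]{S4}.

\subsection{Soergel bimodules}

Grade $R$ by $\deg\hg^*=2$. For graded $R$-bimodules we put
$B(1)^k:=B^{k+1}$, $BB':=B\ot_RB'$ and $\ov B:=B\ot_R\RM$. We write
$\Hom^k(B,B')$ for the bimodule maps of degree $k$, and $\Hom^\bullet$
for the sum over all $k$. Isomorphisms have degree zero.

Let $R^s$ be the ring of $s$-invariants and $B_s:=R\ot_{R^s}R(1)$. The
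category $\BC$ of \emph{Soergel bimodules} consists of the summands of
finite sums of shifts of products $B_{s_1}\cdots B_{s_r}$. Its objects
are graded free of finite rank as right $R$-modules. The Krull-Schmidt
theorem holds in $\BC$, since the algebras $\End^0(B)$ are finite
dimensional. We quote the following from \cite[Theorems 1.10, 5.3,
5.15 and Satz 6.14]{S3}, in the normalization of \cite[\S3.5]{EW1}.

\begin{thm}[Soergel]\label{thm:soergel}\leavevmode
\begin{enumerate}
\item There is a ring isomorphism $\ch$ from the split Grothendieck
group of $\BC$ to $\HC$, with $\ch(B_s)=\un H_s$ and
$\ch(B(1))=v\ch(B)$. For $B\in\BC$ one has
$\ch(B)\in\sum_y\ZM_{\ge0}[v^{\pm1}]H_y$.
\item The indecomposable objects of $\BC$ are the $B_x(k)$, for
$x\in W$ and $k\in\ZM$. Here $B_x$ is a summand of
$B_{s_1}\cdots B_{s_r}$ for any reduced expression $x=s_1\cdots s_r$,
and $\ch(B_x)\in H_x+\sum_{y<x}\ZM[v^{\pm1}]H_y$.
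\item Let $\ch(B)=\sum h_zH_z$ and $\ch(B')=\sum h'_zH_z$ be
bar-invariant. Then $\Hom^\bullet(B,B')$ is a graded free right
$R$-module. The number of its generators of degree $k$ is the
coefficient of $v^k$ in $\sum_zh_zh'_z$.
\end{enumerate}
\end{thm}

We record the consequences that we need. By (2), $B_x$ lives in the
degrees $-\ell(x)+2\ZM_{\ge0}$, and $\dim B_x^{-\ell(x)}\le1$. If
$\ch(B_y)=\un H_y$ and $\ch(B_z)=\un H_z$, then (3) gives
\begin{equation}\label{eq:schur}
\Hom^k(B_y,B_z)=0\ \text{ for }k<0,\qquad
\Hom^0(B_y,B_z)=\begin{cases}\RM&\text{if }y=z,\\0&\text{if }y\ne z.\end{cases}
\end{equation}
Likewise, if $\ch(B)=\un H_w$ then $\End^0(B)=\RM$. So $B$ is
indecomposable, and $B\cong B_w$ by (2). Finally, objects with equal
characters are isomorphic, by (1). Hence
\begin{equation}\label{eq:descent}
B_zB_s\cong B_z(1)\oplus B_z(-1)\qquad\text{if $\ch(B_z)=\un H_z$ and $zs<z$.}
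\end{equation}

\subsection{Invariant forms}\label{sec:forms}

A \emph{polarization} of $B\in\BC$ is a graded symmetric form
$\langle-,-\rangle:B\times B\to R$ such that
\[
\langle br,b'\rangle=\langle b,b'\rangle r,\qquad
\langle rb,b'\rangle=\langle b,rb'\rangle\qquad(r\in R),
\]
and which identifies $B$ with its dual as a right $R$-module. It
induces a non-degenerate real form on $\ov B$. A bimodule map $f$
between polarized bimodules has an adjoint $f^*$, which is a bimodule
map of the same degree. We denote orthogonal direct sums by $\perp$.

Suppose that $\ch(B_x)=\un H_x$. A polarization of $B_x$ is an
\emph{intersection form} if the real number
$\langle c_x,\rho^{\ell(x)}c_x\rangle$ is positive for some
$c_x\in B_x^{-\ell(x)}$. Such a $c_x$ spans $B_x^{-\ell(x)}$. As
$\End^0(B_x)=\RM$, two intersection forms differ by a positive scalar,
and so are isometric. We use the abbreviation
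\[
S(x):\quad\text{$\ch(B_x)=\un H_x$, and $B_x$ has an intersection form.}
\]
Whenever $S(x)$ holds we fix an intersection form on $B_x$, and a
vector $c_x$.

For $n\in\ZM$ and $y\in W$ put
\[
\e_n(y):=\begin{cases}(-1)^j&\text{if $n-\ell(y)=2j$ with $j\in\ZM_{\ge0}$,}\\
0&\text{otherwise.}\end{cases}
\]
A polarized bimodule is \emph{positive of weight $n$} if it is an
orthogonal sum of copies of bimodules $B_y$, where $S(y)$ holds,
$\e_n(y)\ne0$, and $B_y$ carries $\e_n(y)$ times its intersection
form.

\begin{lem}\label{lem:criterion}
Let $B$ be polarized, and isomorphic to a sum of unshifted bimodules
$B_y$ satisfying $S(y)$. Then $B$ is positive of weight $n$ if and
only if
\[
f^*f\in\e_n(y)\RM_{\ge0}\qquad\text{for all these $y$ and all }f\in\Hom^0(B_y,B).
\]
In this case $f^*f\ne0$ whenever $f\ne0$.
\end{lem}

\begin{proof}
Put $M_y:=\Hom^0(B_y,B)$. By \eqref{eq:schur} we have an orthogonal
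decomposition $B=\bigoplus M_y\ot_\RM B_y$. The form on
$M_y\ot_\RM B_y$ is the product of the intersection form and the real
symmetric form $(f,g)\mapsto f^*g$ on $M_y$. The latter is therefore
non-degenerate, so it is definite if it is semidefinite. Now choose an
orthogonal basis of each $M_y$.
\end{proof}

\subsection{Induced forms}\label{sec:induced}

Let $B$ be polarized and $s\in S$. Identify $BB_s$ with
$B\ot_{R^s}R(1)$. The Demazure operator
$\partial_s(r):=(r-sr)/\alpha_s$ is $R^s$-linear, so we may define the
\emph{induced form} on $BB_s$ by
\[
\langle b\ot r,b'\ot r'\rangle:=\partial_s(\langle b,b'\rangle)\,rr'.
\]
This is a polarization. Indeed, $R=R^s\oplus\alpha_sR^s$, and if
$\{e_j\}$, $\{e^j\}$ are dual bases of the right $R$-module $B$ then
\begin{equation}\label{eq:bases}
\{e_j\ot1,\ e_j\alpha_s\ot1\}\qquad\text{and}\qquad
\{\tfrac12e^j\alpha_s\ot1,\ \tfrac12e^j\ot1\}
\end{equation}
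are dual bases of $BB_s$. The construction respects orthogonal sums.
For a bimodule map $f$ we have $(f\ot1)^*=f^*\ot1$, and we shall write
$f$ in place of $f\ot1$.

Consider the maps of degree one
\begin{align*}
m&:BB_s\to B,&m(b\ot r)&=br,\\
m^*&:B\to BB_s,&m^*(b)&=\tfrac12(b\alpha_s\ot1+b\ot\alpha_s).
\end{align*}
They are adjoint, because
$\partial_s(\alpha_sr)+\alpha_s\partial_s(r)=2r$. Both are natural in
$B$. For $\lambda\in\hg^*$ and $\gamma:=\lambda(\alpha_s^\vee)$ we
have
\begin{equation}\label{eq:slide}
\gamma\,mm^*(b)=b\lambda-b\,s(\lambda),\qquad
\gamma\,m^*m(b\ot1)=b\lambda\ot1-b\ot s(\lambda).
\end{equation}
The first identity says that $mm^*(b)=b\alpha_s$. The second follows
by moving the $s$-invariant element $\lambda-\frac\gamma2\alpha_s$
across the tensor sign.

\begin{lem}\label{lem:descent}
Assume $S(y)$, $S(z)$ and $zs<z$.
\begin{enumerate}
\item If $f\in\Hom^0(B_y,B_zB_s)$ then $f^*f=0$.
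\item If $0\ne\nu\in\Hom^{-1}(B_y,B_zB_s)$ then $m\nu\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\iota:B_z\to B_zB_s$ be the inclusion of the summand $B_z(1)$ in
\eqref{eq:descent}; it has degree $-1$. By \eqref{eq:schur}, every map
$B_y\to B_zB_s$ of degree $\le0$ factors through $\iota$. Since
$\iota^*\iota\in\End^{-2}(B_z)=0$, we get (1). In (2) we must have
$y=z$, and $\nu$ is a non-zero multiple of $\iota$. So $\nu(c_z)$ is a
non-zero element of degree $-\ell(z)-1$, that is, a non-zero multiple
of $c_z\ot1$. But $m(c_z\ot1)=c_z$.
\end{proof}

\section{Laplace complexes}\label{sec:laplace}

For $x\in W$ let $L_x$ be the operator
$b\mapsto\rho\cdot b-b\cdot x^{-1}(\rho)$. It is defined on every
bimodule and commutes with every bimodule map. A \emph{Laplace complex
for $x$} is a sequence $E$ of polarized Soergel bimodules $E_i$, zero
for $i<0$ and for $i\gg0$, with bimodule maps $d:E_i\to E_{i+1}$ of
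degree one such that
\[
d^2=0\qquad\text{and}\qquad dd^*+d^*d=L_x.
\]
Its \emph{character} is $\ch(E):=\sum_i(-v)^i\ch(E_i)$.

We need two operations on Laplace complexes. The first is the tensor
product with Rouquier's complex $B_s\to R$, suitably scaled.

\begin{lem}\label{lem:tensor}
Let $(E,d)$ be a Laplace complex for $x$, and let $xs>x$. Put
$\gamma:=(x^{-1}\rho)(\alpha_s^\vee)>0$ and
\[
G_i:=E_iB_s\perp E_{i-1},\qquad D(b,e):=(db,\ \sqrt\gamma\,mb-de).
\]
Then $(G,D)$ is a Laplace complex for $xs$, and $\ch(G)=\ch(E)H_s$.
\end{lem}

\begin{proof}
The number $\gamma$ is positive by \eqref{eq:pos}. The adjoint of $D$
is $D^*(b,e)=(d^*b+\sqrt\gamma\,m^*e,\,-d^*e)$. By naturality, $m$ and
$m^*$ commute with $d$ and $d^*$. Hence $D^2=0$, and the mixed terms
of $DD^*+D^*D$ cancel. Its diagonal terms are
\[
L_x\ot1+\gamma\,m^*m\ \text{ on }E_iB_s,\qquad
L_x+\gamma\,mm^*\ \text{ on }E_{i-1}.
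\]
Both equal $L_{xs}$, by \eqref{eq:slide} with $\lambda=x^{-1}\rho$.
Lastly, $\ch(G)=\ch(E)(\un H_s-v)$.
\end{proof}

The second operation removes an orthogonal summand.

\begin{lem}\label{lem:square}
Let $(G,D)$ be a Laplace complex for $w$. Assume $S(y)$, let $i\ge1$,
and let $\nu\in\Hom^{-1}(B_y,G_i)$ be such that the real number
$a:=(D\nu)^*(D\nu)$ is non-zero. Then $G=K\perp G'$, where $K$ and
$G'$ are Laplace complexes for $w$, the non-zero terms of $K$ are
\[
K_{i-1}\cong B_y,\qquad K_i\cong B_y(1)\oplus B_y(-1),\qquad K_{i+1}\cong B_y,
\]
and $K_{i-1}$ carries $-a$ times the intersection form. Moreover
$\ch(G')=\ch(G)$.
\end{lem}

We call $K$ the \emph{square} generated by $\nu$.

\begin{proof}
We have $\nu^*\nu\in\End^{-2}(B_y)=0$. Therefore
\[
(D^*\nu)^*(D^*\nu)+(D\nu)^*(D\nu)=\nu^*L_w\nu=L_w\nu^*\nu=0.
\]
Put $\nu':=D^*D\nu\in\Hom^1(B_y,G_i)$, and consider the three maps
\[
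D^*\nu:B_y\to G_{i-1},\qquad(\nu,\nu'):B_y\oplus B_y\to G_i,\qquad
D\nu:B_y\to G_{i+1}.
\]
If $j$ is one of these maps, then $j^*j$ is respectively
\[
-a,\qquad\begin{pmatrix}0&a\\a&\nu'^*\nu'\end{pmatrix},\qquad a.
\]
In each case $j^*j$ is invertible. So $j$ is injective, and
$j(j^*j)^{-1}j^*$ is an orthogonal projection onto its image. The
three images are graded subbimodules, and we take them to be $K_{i-1}$,
$K_i$ and $K_{i+1}$. They are as described, and $G=K\perp K^\perp$.

The equations $D^2=0$, $(D^*)^2=0$ and
\[
D(D^*\nu)=\nu L_w-\nu',\qquad D\nu'=(D\nu)L_w
\]
show that $K$ is stable under $D$ and $D^*$. Hence so is
$G':=K^\perp$, and both are Laplace complexes for $w$. Finally
$\ch(K)=(-v)^{i-1}\bigl(1-v(v+v^{-1})+v^2\bigr)\un H_y=0$.
\end{proof}

\section{Proof of Soergel's conjecture}\label{sec:SC}

Along with $S(w)$ we prove two statements:
\begin{align*}
\Lap(w):&\quad\begin{array}{l}
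\text{there is a Laplace complex $F$ for $w$ with $\ch(F)=H_w$,}\\
\text{$F_0\cong B_w$, and each $F_i$ positive of weight $\ell(w)-i$;}
\end{array}\\
\Pos(w):&\quad\begin{array}{l}
\text{whenever $w=xs>x$ with $s\in S$, the bimodule $B_xB_s$}\\
\text{with its induced form is positive of weight $\ell(w)$.}
\end{array}
\end{align*}

\begin{thm}\label{thm:main}
$S(w)$, $\Lap(w)$ and $\Pos(w)$ hold for all $w\in W$.
\end{thm}

\begin{proof}
We use induction on $\ell:=\ell(w)$. For $w=\id$ take $F=F_0=R$, with
the form given by multiplication. Now let $w=xs>x$ be any
factorization with $s\in S$. Let $E$ be a complex as in $\Lap(x)$, and
let $G$ be the Laplace complex for $w$ given by Lemma
\ref{lem:tensor}. Then $G_0=B_xB_s$ and $\ch(G)=H_w$. Throughout the
proof $y$ and $z$ denote elements of length less than $\ell$, so that
$S(y)$ and $S(z)$ hold.

\medskip\noindent\emph{Step 1: maps of degree zero.}
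Let $i\ge1$. The bimodule $E_i$ is an orthogonal sum of bimodules
$B_z$ with $\ell(z)\le\ell-1-i$ and signs $\e_{\ell-1-i}(z)$. Write
\[
G_i=A_i\perp N_i,
\]
where $N_i$ is the sum of the summands $B_zB_s$ of $E_iB_s$ with
$zs<z$, and $A_i$ is the sum of the remaining ones and of $E_{i-1}$.

If $zs>z$ then $\ell(zs)<\ell$, so $\Pos(zs)$ holds. Multiplying the
form by $\e_{\ell-1-i}(z)$ makes $B_zB_s$ positive of weight $\ell-i$.
The bimodule $E_{i-1}$ is positive of the same weight, and hence so is
$A_i$. For $f\in\Hom^0(B_y,G_i)$, the component of $f$ in $N_i$
contributes nothing to $f^*f$, by Lemma \ref{lem:descent}(1). So Lemma
\ref{lem:criterion} gives
\begin{equation}\label{eq:step1}
\begin{gathered}
f^*f\in\e_{\ell-i}(y)\RM_{\ge0},\\
\text{and $f^*f\ne0$ if the component of $f$ in $A_i$ is non-zero.}
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2: maps of degree $-1$.}
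Let $i\ge1$ and $0\ne\nu\in\Hom^{-1}(B_y,G_i)$. By \eqref{eq:schur},
$\nu$ lands in $N_i\subset E_iB_s$. The component of $D\nu$ in
$E_i\subset A_{i+1}$ is thus $\sqrt\gamma\,m\nu$. This is non-zero, by
Lemma \ref{lem:descent}(2) applied to each summand of $N_i$. Applying
\eqref{eq:step1} to $D\nu:B_y\to G_{i+1}$, we find that
\begin{equation}\label{eq:step2}
(D\nu)^*(D\nu)\text{ is non-zero, of sign }\e_{\ell-i-1}(y).
\end{equation}

\medskip\noindent\emph{Step 3: removing squares.}
By \eqref{eq:step2} and Lemma \ref{lem:square}, any such $\nu$
generates a square, which splits off orthogonally. Statement
\eqref{eq:step2} applies in particular to maps into the complement, so
we can repeat this. The total rank drops each time. We end with a
decomposition
\[
G=F\perp(\text{an orthogonal sum of squares}),
\]
where $F$ is a Laplace complex for $w$ with $\ch(F)=H_w$, and
$\Hom^{-1}(B_y,F_i)=0$ for all $y$ and all $i\ge1$.

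Let $i\ge1$. By \eqref{eq:descent}, $G_i$ is a sum of bimodules $B_y$
and $B_z(1)\oplus B_z(-1)$. The same is true of every term of a
square, and hence, by Krull-Schmidt, of $F_i$. But $F_i$ has no
summand $B_z(1)$, so it is a sum of unshifted bimodules $B_y$. By
\eqref{eq:step1} and Lemma \ref{lem:criterion}, $F_i$ is positive of
weight $\ell-i$.

\medskip\noindent\emph{Step 4: the character of $F_0$.}
Only squares with $i=1$ meet $G_0$. By Lemma \ref{lem:square} and
\eqref{eq:step2}, each of them contributes a summand $B_y$ with
$\ell(y)\le\ell-2$ and sign $-\e_{\ell-2}(y)=\e_\ell(y)$. So
\begin{equation}\label{eq:G0}
B_xB_s=F_0\perp C,
\end{equation}
where $C$ is positive of weight $\ell$ and has only summands $B_y$
with $\ell(y)\le\ell-2$. In particular
$\ch(F_0)=\un H_x\un H_s-\ch(C)$ is bar-invariant. On the other hand,
Step 3 shows that
\[
\ch(F_0)=H_w-\sum_{i\ge1}(-v)^i\ch(F_i)\ \in\ H_w+\sum_yv\ZM[v]H_y.
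\]
These two properties characterize $\un H_w$. Hence $\ch(F_0)=\un H_w$
and $F_0\cong B_w$.

\medskip\noindent\emph{Step 5: the sign of $F_0$.}
It remains to check that the polarization of $F_0$ is an intersection
form. The vector $c:=c_x\ot1$ has degree $-\ell$. Since $C$ vanishes
in this degree, $c\in F_0$. The vector $Dc\in F_1$ is non-zero, as its
component in $E_0\subset G_1$ is $\sqrt\gamma\,c_x$. It has degree
$1-\ell$, and $F_1$ is positive of weight $\ell-1$. So $Dc$ is a
linear combination of the vectors $c_z$ in summands $B_z$ with
$\ell(z)=\ell-1$, and these summands carry their intersection forms.
Therefore
\[
0<\langle Dc,\rho^{\ell-1}Dc\rangle=\langle c,\rho^{\ell-1}L_wc\rangle
=\langle c,\rho^{\ell}c\rangle-\langle c,\rho^{\ell-1}c\rangle\,w^{-1}(\rho).
\]
The last pairing has degree $-2$ and so vanishes. Thus
$\langle c,\rho^\ell c\rangle>0$.

This proves $S(w)$ and $\Lap(w)$. It also shows, by \eqref{eq:G0},
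that $B_xB_s$ is positive of weight $\ell$. As the factorization
$w=xs$ was arbitrary, $\Pos(w)$ holds.
\end{proof}

Theorem \ref{thm:SC} is now proved.

\begin{example}
Let $m_{st}\ge3$, $x=st$ and $w=sts$. The three scalars of Lemma
\ref{lem:tensor} are $\gamma_1=\rho(\alpha_s^\vee)$,
$\gamma_2=(s\rho)(\alpha_t^\vee)$ and
$\gamma_3=(ts\rho)(\alpha_s^\vee)$. The complex $E$ is
$B_sB_t\to B_t\perp B_s\to R$. There is one square, generated by the
map $\nu:B_s\to B_sB_s\subset G_1$ with $r\ot r'\mapsto r\ot1\ot r'$.
One finds
\[
(D\nu)^*(D\nu)=\gamma_1+\gamma_3,\qquad
(D^*\nu)^*(D^*\nu)=\gamma_2\,\partial_s(\alpha_t).
\]
So \eqref{eq:introkey} reads
$2\cos(\pi/m_{st})\gamma_2=\gamma_1+\gamma_3$, and the positivity of
the right side is what splits $B_s$ off $B_sB_tB_s$.
\end{example}

\begin{remark}
The only facts about $\hg$ that we have used are Theorem
\ref{thm:soergel} and the existence of an element $\rho$ satisfying
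\eqref{eq:pos}.
\end{remark}

\section{Hard Lefschetz and the Hodge-Riemann bilinear relations}

We now derive Theorems \ref{thm:HL} and \ref{thm:HR} from the
complexes just built. The argument for hard Lefschetz is the standard
one, as in \cite[\S2]{EW1}, and the signature count in the middle
degree is like that of \cite[\S5]{EW1}. In the other degrees an
explicit identity takes the place of the limiting argument.

\subsection{Exactness}

For polarized $B$, the first basis in \eqref{eq:bases} shows that the
sequence
\begin{equation}\label{eq:ses}
0\to\ov B\xrightarrow{\ m^*\ }\ov{BB_s}\xrightarrow{\ m\ }\ov B\to0
\end{equation}
is exact.

\begin{lem}\label{lem:exact}
Let $F$ be a complex for $w$ built by the recursion of
\S\ref{sec:SC}. Then the cohomology of $(\ov F,D)$ vanishes outside
internal degree $\ell(w)$.
\end{lem}

\begin{proof}
This is clear for $w=\id$. Otherwise let $E$ and $G$ be as in
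\S\ref{sec:SC}. By \eqref{eq:ses}, $b\mapsto(m^*b,0)$ is an injective
chain map $\ov E\to\ov G$ of internal degree one, and its cokernel is
the cone of an isomorphism. So it induces an isomorphism on
cohomology. As $\ov F$ is a summand of $\ov G$, the lemma follows by
induction.
\end{proof}

\subsection{Proof of Theorems \ref{thm:HL} and \ref{thm:HR}}

Let $w=xs>x$ have length $\ell$, and assume both theorems for shorter
elements; they are trivial for the identity. Put $V_i:=\ov{F_i}$, so
that $V_0=\ov{B_w}$. On these spaces $DD^*+D^*D=\rho$, and $D$, $D^*$
commute with $\rho$. For $k\ge0$ and $a,b\in V_i^{-k}$ write
$(a,b):=\langle a,\rho^kb\rangle$, and let $P_i^{-k}\subset V_i^{-k}$
be the kernel of $\rho^{k+1}$. For $k\ge1$ we then have
\begin{equation}\label{eq:norms}
(a,a)=(Da,Da)+(D^*a,D^*a).
\end{equation}
For $i\ge1$ the bimodule $F_i$ is positive of weight $\ell-i$. By
induction $V_i$ satisfies hard Lefschetz, and $(-,-)$ is
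$(-1)^{(\ell-i-k)/2}$-definite on $P_i^{-k}$. We need only consider
$V_0^{-k}$ for $k\equiv\ell\bmod2$, as it is zero otherwise.

\medskip\noindent\emph{Hard Lefschetz.}
Let $k\ge1$ and $b\in V_0^{-k}$ with $\rho^kb=0$. Then
$Db\in P_1^{-k+1}$ and $(Db,Db)=(b,b)=0$. So $Db=0$, and $b=0$ by
Lemma \ref{lem:exact}. Since $\dim V_0^{-k}=\dim V_0^k$, Theorem
\ref{thm:HL} holds for $w$.

\medskip\noindent\emph{The Hodge-Riemann relations for $k\ge1$.}
Put $\e:=(-1)^{(\ell-k)/2}$, and let $b\in P_0^{-k}$. By hard
Lefschetz for $V_1$ we can write uniquely
\[
Db=p+\rho q,\qquad p\in P_1^{-k+1},\quad q\in V_1^{-k-1}.
\]
Set $u:=b-D^*q$. We have $\rho u=D^*(Db-\rho q)=D^*p$ and
$\rho Dq=-Dp$. As $\rho^kp=0$, it follows that $u\in P_0^{-k}$ and
$Dq\in P_2^{-k}$. Using $\rho^kp=0$ again, together with
\eqref{eq:norms}, we get
\begin{gather*}
(b,b)=(p,p)+(q,q),\qquad(b,D^*q)=(q,q),\\
(D^*q,D^*q)=(q,q)-(Dq,Dq).
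\end{gather*}
Therefore
\[
(u,u)=(p,p)-(Dq,Dq).
\]
The form is $\e$-definite on $P_1^{-k+1}$ and $(-\e)$-definite on
$P_2^{-k}$. So $\e(u,u)>0$ unless $p=0$ and $Dq=0$. In that case Lemma
\ref{lem:exact} gives first $q=Db'$ with $b'\in V_0^{-k-2}$, and then
$b=\rho b'$. Hence $\rho^{k+2}b'=0$, so $b'=0$ by hard Lefschetz, and
$b=0$.

Thus $\e(u,u)>0$ for all $b\ne0$. In particular the linear
endomorphism $b\mapsto u$ of $P_0^{-k}$ is injective, hence
surjective, and the form is $\e$-definite on $P_0^{-k}$.

\medskip\noindent\emph{The Hodge-Riemann relations for $k=0$.}
Here $\ell$ is even. Put $U:=\ov{B_xB_s}$. By \eqref{eq:G0} and what
has been proved so far, $U$ satisfies hard Lefschetz, and its
Lefschetz form is $(-1)^{\ell/2-j}$-definite on the primitive subspace
of degree $-2j$ for each $j\ge1$. For $j\ge0$ let $p_j$ be the
dimension of that subspace, and let $\sigma$ be the signature on the
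primitive subspace of degree $0$.

By \eqref{eq:ses}, $m^*((\ov{B_x})^{-1})$ is an isotropic subspace of
$U^0$ of half the dimension. So $U^0$ has signature zero, and the
primitive decomposition gives
\[
\sigma+(-1)^{\ell/2}\sum_{j\ge1}(-1)^jp_j=0.
\]
Also $\dim U^{2j}=\dim(\ov{B_x})^{2j-1}+\dim(\ov{B_x})^{2j+1}$ by
\eqref{eq:ses}, whence
\[
\sum_{j\ge0}(-1)^jp_j=\sum_{j\in\ZM}(-1)^j\dim U^{2j}=0.
\]
Together these give $\sigma=(-1)^{\ell/2}p_0$. So the form is
$(-1)^{\ell/2}$-definite on the primitive subspace of $U^0$, which
contains $P_0^0$. This completes the proof of Theorem \ref{thm:HR}.
\qed

\end{document}
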